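\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\CE{\mathcal E}
\def\CP{\mathcal P}
\def\CB{\mathcal B}
\def\CC{\mathcal C}
\def\dist{\operatorname{dist}}
\def\vol{\operatorname{vol}}

\title{Multiplicity results for Allen--Cahn equations and systems without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the system $\eps^2\Delta u=\nabla W(u)$ on a compact Riemannian manifold, with Neumann conditions if there is a boundary. We prove that the number of nonconstant solutions tends to infinity as $\eps\to0$ whenever the coercive potential $W$ has two non-degenerate local minima and finitely many critical values. No symmetry of $W$ and no genericity of the metric are required. When the wells have equal depth, every term of the volume spectrum, multiplied by the surface tension, is a limit of critical values. For wells of finite order the rate is polynomial, and the number of solutions grows at least like a power of $1/\eps$. This extends results that Passaseo, Gaspar--Guaraco and Dey obtained for even potentials. The proofs are based on the photography method.
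\end{abstract}

\emph{2020 Mathematics Subject Classification:} 35J50,35B25, 49Q20, 58E05.

\emph{Key words and phrases:} Allen--Cahn systems, photography method, $\Gamma$-convergence, volume spectrum.

\section{Introduction}

Throughout the paper $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\ge2$, whose boundary may be empty, and $W\in C^2(\R^N)$, $N\ge1$, satisfies $\min W=0$. For $\eps>0$ we look for maps $u\colon M\to\R^N$ such that
\begin{equation}\label{pde}
\begin{cases}
-\eps\Delta u+\dfrac1\eps\nabla W(u)=0&\text{in }M,\\
\partial_\nu u=0&\text{on }\partial M.
\end{cases}
\end{equation}
These are the critical points of
\[
\CE_\eps(u)=\int_M\Big(\frac\eps2|\nabla u|^2+\frac1\eps W(u)\Big)\,dv_g .
\]

On an interval, a bistable scalar equation acquires more and more solutions as $\eps\to0$ \cite{CI}. In higher dimensions the same holds for an \emph{even} double-well potential, by the work of Passaseo \cite{Pa} and of Gaspar and Guaraco \cite{GG}. Dey \cite{De} showed that the corresponding min-max values converge to a multiple of the volume spectrum of $M$. These results depend on the symmetry $u\mapsto-u$. Without it one has a coercive functional on a linear space, and the min-max values in question are not even defined.

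Our aim is to show that unbounded multiplicity requires no symmetry, for equations and for systems. We put $Z=W^{-1}(0)$ and use the following assumptions.
\begin{itemize}
\item[(A1)] There is $R>0$ such that $\nabla W(y)\cdot y>0$ for $|y|\ge R$.
\item[(A2)] $W$ has finitely many critical values.
\item[(A3)] There are $c>0$ and $\varrho\ge2$ such that $W(y)\ge c\dist(y,Z)^\varrho$ for $|y|\le R$.
\end{itemize}
Assumption (A2) serves only to tell our solutions from the constant ones, and (A3) serves only to obtain rates. Under (A1), both hold for Morse functions, with $\varrho=2$, and for real analytic functions.

We recall the definition of the volume spectrum. All homology and cohomology is singular, with $\Z_2$ coefficients. Let $X$ be a metric space with a continuous involution, let $F\colon X\to[0,\infty)$ be invariant, and put $X^t=\{F\le t\}$. Let $\overline{X^t}$ be the quotient of the set of non-fixed points of $X^t$, and let $\lambda\in H^1(\overline{X^t})$ be the class of the double cover. We set
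\[
c_p(F)=\inf\{t:\lambda^p\ne0\text{ in }H^p(\overline{X^t})\}.
\]
Let $\CC\subset L^1(M)$ consist of the characteristic functions of sets of finite perimeter, with the involution $v\mapsto1-v$. Perimeter is measured in the interior of $M$. The \emph{volume spectrum} of Gromov and Guth \cite{Gr,Gu} is the sequence $\omega_p=c_p(\mathrm{Per})$. We do not impose the no concentration of mass condition of \cite{LMN}; see Remark~\ref{dey}.

Finally, $d_W$ denotes the degenerate distance on $\R^N$ associated with the length $\int\sqrt{2W(\gamma)}\,|\gamma'|$. We can now state our results.

\begin{main}\label{A}
Let (A1) and (A2) hold, and suppose that $W$ has at least two non-degenerate local minimizers. Then for every $j$ there is $\eps_j>0$ such that, for all $\eps\in(0,\eps_j)$, problem \eqref{pde} has at least $j$ nonconstant solutions with distinct energies.
\end{main}

Theorem~\ref{A} follows from two more precise statements. The first treats wells of equal depth, which may be degenerate or of positive dimension.

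\begin{main}\label{B}
Let (A1) and (A2) hold, and suppose that $Z$ is the disjoint union of two nonempty compact sets $Z_0,Z_1$. Put $\sigma=d_W(Z_0,Z_1)>0$. For every $p\ge1$ and all small $\eps$, problem \eqref{pde} has a nonconstant solution $u_{\eps,p}$ of Morse index at most $p$, and
\[
\lim_{\eps\to0}\CE_\eps(u_{\eps,p})=\sigma\omega_p .
\]
If (A3) also holds and $\alpha=1/(\varrho+17)$, there are $c,C,\eps_0>0$ such that, for $\eps<\eps_0$, these solutions can be chosen with
\begin{equation}\label{rate}
|\CE_\eps(u_{\eps,p})-\sigma\omega_p|\le Cp^2\eps^\alpha\qquad\text{for all }1\le p\le c\,\eps^{-\alpha/2}.
\end{equation}
In this case there are at least $c\,\eps^{-\alpha/(2n)}$ nonconstant solutions with distinct energies.
\end{main}

The second treats a metastable well.

\begin{main}\label{C}
Let (A1) and (A2) hold, and let $y_0$ be a non-degenerate local minimizer with $W(y_0)>0$. There is $c_*=c_*(n,W,y_0)>0$ such that, for every $k\ge1$ and all small $\eps$, problem \eqref{pde} has a nonconstant solution $u_{\eps,k}$, and
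\[
\lim_{\eps\to0}\eps^{1-n}\big(\CE_\eps(u_{\eps,k})-\CE_\eps(y_0)\big)=kc_* .
\]
\end{main}

\begin{remark}
For scalar Morse potentials satisfying (A1), the hypothesis of Theorem~\ref{A} is also necessary. If there is only one local minimizer $y_0$, then $W'(y)(y-y_0)>0$ for $y\ne y_0$. Testing \eqref{pde} with $u-y_0$ then gives $u\equiv y_0$.
\end{remark}

\begin{remark}
There is no analogous statement for arbitrary Dirichlet data. On a Euclidean ball, with a constant boundary value in $Z$, Pohozaev's identity leaves only the constant solution.
\end{remark}

\begin{example}
Theorem~\ref{B} applies with $\alpha=1/19$ to $W(u)=u^2(1-u)^2(1+u^2)$. It also applies to $W(y)=\prod_{i=1}^m|y-a_i|^2$, for any $m\ge2$ distinct points of $\R^N$. In the second case each splitting of the wells into two groups gives a rescaled copy of the volume spectrum.
\end{example}

Our starting point is the photography method of Benci and Cerami \cite{BC}, in the form developed by Benci, Nardulli, Osorio Acevedo and Piccione \cite{BNOP} and by Corona, Nardulli, Oliver-Bonafoux, Orlandi and Piccione \cite{CNOOP}. There, recovery sequences for a $\Gamma$-limit send a model space into a sublevel set, the lower bound provides a map back, and the composition is homotopic to the identity. The model is $M$ or $\partial M$, and the outcome is a topological lower bound, independent of $\eps$, for a problem with a small mass constraint. See \cite{ACNPP} for systems and \cite{ANP} for a survey.

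For Theorem~\ref{B} we take as models the sublevel sets, at all heights, of a relaxed perimeter. Perimeter is unchanged when the two phases are exchanged, whether or not $W$ is symmetric. This forces the models to have homology, and the two maps carry it to $\CE_\eps$ without being equivariant. For Theorem~\ref{C} the model is a space of unordered configurations of points, as in the work of Bahri and Coron \cite{BCo}.

Several earlier results apply to potentials that are not even. Pacard and Ritor\'e \cite{PR} construct scalar solutions near non-degenerate separating minimal hypersurfaces. Together with Zhou's theorem \cite{Zh}, this gives unbounded multiplicity for wells of equal depth when $M$ is closed, $3\le n\le7$ and $g$ is generic. Jerrard and Sternberg \cite{JS} obtain critical points from suitable saddle points of a $\Gamma$-limit. We know of no earlier divergent lower bound for wells of equal depth that holds for every potential and every metric. Solutions with many spikes, as suggested by Theorem~\ref{C}, are classical for scalar equations with a non-degenerate ground state \cite{GW,LNW,DMP}. Byeon and Tanaka \cite{BT} dispense with non-degeneracy for Schr\"odinger equations. Theorem~\ref{C} needs neither uniqueness nor non-degeneracy of the ground state, and it applies to systems.

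Two quantitative questions remain open. The exponents in Theorem~\ref{B} are not optimized, and we do not reach the count of order $\eps^{-n}$ known for the standard even potential. We also give no rate in Theorem~\ref{C}.

\section{Sketch of the proofs}

We first remove any issue of growth at infinity.

\begin{lemma}\label{PS}
It suffices to prove the theorems when $W(y)=A|y|^2$ for large $|y|$, with $A>0$. In that case $\CE_\eps$ is $C^2$ on $H^1(M,\R^N)$ and satisfies the Palais--Smale condition. Its Hessian is Fredholm and its critical set is compact.
\end{lemma}

\begin{proof}
Replace $W$ by $(1-\chi)W+\chi A|y|^2$, where the smooth radial function $\chi$ increases from $0$ to $1$ on $R\le|y|\le R+1$, and $A|y|^2\ge W$ on that shell. This preserves (A1)--(A3).

Let $\pi$ be the nearest point projection onto $\{|y|\le R\}$. It is $1$-Lipschitz and increases neither potential, so $\sigma$ is unchanged. Testing \eqref{pde} with $u-\pi(u)$ shows that every solution satisfies $|u|\le R$. Thus solutions of the modified problem solve the original one, with the same energy and index.

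The modified potential has bounded second derivatives. The functional is therefore $C^2$, it is coercive, and its gradient is an isomorphism plus a compact map. The critical set is bounded in $H^1$, since $|u|\le R$. The remaining assertions follow.
\end{proof}

From now on $W$ has this form. The next theorem is the version of the photography method used for Theorem~\ref{B}. That symmetric min-max levels can survive a loss of symmetry is an old principle; see \cite{BB} and especially \cite{DL}. Here the two functionals are defined on different spaces.

\begin{main}\label{D}
Let $X$ and $F$ be as in the introduction, with $c_p=c_p(F)<\infty$. Let $\eta>0$ and $L=c_p+3(p+2)\eta$, and suppose that $X^L$ contains no fixed point. Let $E$ be a $C^2$ functional on a separable Hilbert space $H$, and assume the following.
\begin{itemize}
\item[(E1)] $E$ satisfies the Palais--Smale condition, has Fredholm Hessian, and has a compact critical set.
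\item[(E2)] There is a continuous map $\CB\colon H\to X$ with $F(\CB(u))\le E(u)+\eta$ whenever $E(u)\le L$.
\item[(E3)] For every compact polyhedron $K$ of dimension at most $p$ and every continuous $f\colon K\to X^L$, there are a continuous map $\CP\colon K\to H$ and a homotopy $f_t$ from $f$ to $\CB\circ\CP$ such that
\[
E(\CP(z))\le F(f(z))+\eta,\qquad F(f_t(z))\le F(f(z))+\eta .
\]
\end{itemize}
Then $E$ has a critical point $u$ of Morse index at most $p$ with $|E(u)-c_p|\le3(p+2)\eta$.
\end{main}

\begin{proof}
For $0\le j\le p+1$ put
\[
a_j=c_p-3(p+2-j)\eta,\qquad b_j=c_p+3(j+1)\eta .
\]
Let $Y_j$ be the pair $(X^{b_j},X^{a_j})$, and let $\overline Y_j$ be the quotient pair. We claim that
\begin{equation}\label{persist}
H_j(Y_j)\to H_j(Y_{j+1})\quad\text{is nonzero for some }j\le p .
\end{equation}
Suppose not. The transfer sequence of a double cover,
\[
H_j(Y_i)\longrightarrow H_j(\overline Y_i)\xrightarrow{\ \partial\ }H_{j-1}(\overline Y_i),
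\]
is exact and natural. We deduce by induction on $j\le p$ that $H_j(\overline Y_0)\to H_j(\overline Y_{j+1})$ is zero. Indeed, if $x\in H_j(\overline Y_0)$, then $\partial x$ vanishes in $\overline Y_j$. Hence the image of $x$ in $\overline Y_j$ comes from $H_j(Y_j)$, and so it vanishes in $\overline Y_{j+1}$.

Since $b_0>c_p$, some class in $H_p(\overline{X^{b_0}})$ pairs nontrivially with $\lambda^p$. By the case $j=p$, it is homologous in $\overline{X^L}$ to a class of $\overline{X^{a_{p+1}}}$. This contradicts $a_{p+1}<c_p$ and proves \eqref{persist}.

Let $0<\tau<\eta/4$. By the theorem of Marino and Prodi \cite{MP}, (E1) yields a $C^2$ functional $\tilde E$ with $\|\tilde E-E\|_{C^2}\le\tau$ that satisfies the Palais--Smale condition and has finitely many critical points, all non-degenerate. With $j$ as in \eqref{persist}, choose regular values
\[
a\in(a_j+\eta+\tau,\,a_j+2\eta-\tau),\qquad b\in(b_j+\eta+\tau,\,b_j+2\eta-\tau).
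\]
Write a class that survives in \eqref{persist} as $f_*x$, where $f\colon(K,K')\to Y_j$ is defined on a compact polyhedral pair of dimension $j$. By (E2) and (E3), the composition
\[
(K,K')\xrightarrow{\ \CP\ }(\{\tilde E\le b\},\{\tilde E\le a\})\xrightarrow{\ \CB\ }Y_{j+1}
\]
is well defined and homotopic to $f$ as a map into $Y_{j+1}$. The middle pair thus has nonzero homology in degree $j$. By Morse theory, $\tilde E$ has a critical point of index $j$ with value in $(a,b)$.

As $\tau\to0$ these points form a Palais--Smale sequence for $E$. Any limit has index at most $j$, since the Hessians converge in norm.
\end{proof}

Two further ingredients are needed.
\begin{enumerate}
\item For Theorem~\ref{B} we need recovery sequences that depend continuously on parameters. For a single function, the coarea formula selects a good level set, on which one places the optimal profile. In a family this selection cannot be made continuously. We let the level vary slowly over $M$, and arrange that for each of the parameter values it is badly chosen only on a few small balls.
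\item For Theorem~\ref{C} we need two facts about ground states. They lose energy when they approach each other or $\partial M$. Moreover, the sharp inequality that they satisfy remains asymptotically true on a large ball, provided that the barycenter is at the center.
\end{enumerate}

\section{Proof of Theorem~\ref{B}}

In this section $c$ and $C$ denote positive constants that depend only on $(M,g)$, $W$, $Z_0$ and $Z_1$.

\subsection{The volume spectrum}

Call a finite simplicial complex $K$ with a free simplicial involution \emph{$p$-essential} if $\lambda^p\ne0$ on its quotient. Since we use field coefficients, $\lambda^p\neq0$ on $\overline{X^t}$ if and only if some $p$-essential complex maps equivariantly to the non-fixed part of $X^t$.

We may replace $K$ by its $p$-skeleton. We may then send opposite vertices to opposite generic vectors of $\R^{2p+2}$, and so assume that
\begin{equation}\label{embed}
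K=-K\subset\R^{2p+2}\setminus\{0\}.
\end{equation}
The following bounds are standard; compare \cite{Gr,Gu}.

\begin{lemma}\label{growth}
We have $\omega_0=0$ and $cp^{1/n}\le\omega_p\le\omega_{p+1}\le\omega_p+C$. In particular, $\omega_p\le Cp$.
\end{lemma}

\begin{proof}
Choose $p$ disjoint interior balls $B_i$ of radius $cp^{-1/n}$. If $t>\omega_p$, the odd map $v\mapsto\big(\int_{B_i}(v-\frac12)\big)_i$ has a zero on $\CC^t$. The relative isoperimetric inequality in each ball gives $t\ge cp^{1/n}$.

Monotonicity is clear. Let $S_\tau$, $\tau\in[0,1]$, be an $L^1$-continuous path from $\emptyset$ to $M$ with perimeters at most $C$. One can use the sublevel sets of a generic piecewise linear function on a triangulation. An equivariant map $f\colon K\to\CC^t$ extends equivariantly to the suspension of $K$, by $f(z)\cup S_\tau$ for $\tau\ge0$ and $f(z)\setminus S_{-\tau}$ for $\tau\le0$. The extension takes values in $\CC^{t+C}$. The quotient of the suspension is the Thom space of a line bundle, with Thom class $\lambda$. Hence the suspension is $(p+1)$-essential if $K$ is $p$-essential.
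\end{proof}

\subsection{An intermediate functional}

Let $X=BV(M,[0,1])$, with the $L^1$ distance and the involution $v\mapsto1-v$. Write $\|Dv\|$ for the total variation in the interior of $M$. For $\delta>0$ put
\[
\Pi(a)=a(1-a),\qquad F_\delta(v)=\|Dv\|+\frac1\delta\int_M\Pi(v).
\]
The functional $F_\delta$ is invariant and agrees with the perimeter on $\CC$. The only fixed point of the involution is $v\equiv\frac12$, where $F_\delta=\vol(M)/(4\delta)$.

\begin{lemma}\label{smooth}
For small $r>0$ there is a bounded positive linear operator $S_r\colon L^1(M)\to C^2(M)$ with $S_r1=1$ such that, for $v\in X$,
\[
r|\nabla S_rv|+r^2|\nabla^2S_rv|\le C,\quad \|S_rv-v\|_{L^1}\le Cr\|Dv\|,\quad \|DS_rv\|\le(1+Cr)\|Dv\|.
\]
\end{lemma}

\begin{proof}
Fix a finite atlas and a subordinate partition of unity $(\chi_i)$. In the $i$-th chart put $v_i(x)=\int v(x+ry)\psi(y)\,dy$. The mollifier $\psi$ is supported in $\{y_n>0\}$, so this also makes sense in boundary charts. Let $S_rv=\sum\chi_iv_i$. The first two estimates hold for each $v_i$ on the support of $\chi_i$, and hence for $S_rv$. Moreover,
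\[
\nabla S_rv=\sum\chi_i\nabla v_i+\sum(v_i-v)\nabla\chi_i .
\]
The last sum has $L^1$ norm at most $Cr\|Dv\|$. A translation by $ry$ changes $\chi_i$ and the metric coefficients by $O(r)$, so $\int\chi_i|\nabla v_i|\le\int(\chi_i+Cr)\,d|Dv|$. Summing over $i$ gives the third estimate.
\end{proof}

For small $\beta>0$ define
\[
m_\beta=\min\{W(y):\dist(y,Z)\ge\sqrt\beta\},\qquad T=T(\beta)=C_0/m_\beta ,
\]
where $C_0$ is a large constant. Since $W\le C\dist(\cdot,Z)^2$, we may assume $T\ge1/\beta$. Under (A3) we have $T\le C\beta^{-\varrho/2}$. The next lemma is a quantitative form of the constructions of Modica \cite{Mo} and Baldo \cite{Ba}.

\begin{lemma}\label{profile}
There are a Lipschitz function $\phi\colon\R^N\to[0,1]$ and a $C^1$ curve $\gamma\colon\R\to\R^N$ with the following properties.
\begin{itemize}
\item[(a)] $\phi=0$ on $Z_0$, $\phi=1$ on $Z_1$, and $\Pi(\phi)\le TW$. The local Lipschitz constant of $\phi$ is at most $(1+C\beta)\sqrt{2W}/\sigma$.
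\item[(b)] $\gamma$ equals a point of $Z_0$ on $(-\infty,-T]$ and a point of $Z_1$ on $[T,\infty)$. The function $h=\frac12|\gamma'|^2+W(\gamma)$ satisfies $h\le C$ and $\int_\R h\le(1+C\beta)\sigma$.
\end{itemize}
For the quartic potential $W_0(y)=y^2(1-y)^2$ one can also require that $0\le\gamma\le1$, that $\gamma(-t)=1-\gamma(t)$, and that $\phi(1-y)=1-\phi(y)$ on $[0,1]$.
\end{lemma}

\begin{proof}
Let $Z_i^\beta$ be the closed $\sqrt\beta$-neighbourhood of $Z_i$. On these sets $W\le C\beta$, so $\sigma_\beta=d_W(Z_0^\beta,Z_1^\beta)\ge\sigma-C\beta$. Put $\phi=\min\{1,d_W(\cdot,Z_0^\beta)/\sigma_\beta\}$. Then $\Pi(\phi)=0$ on $Z_0^\beta\cup Z_1^\beta$, while $W\ge m_\beta$ elsewhere. This gives (a).

Take a polygonal path in $\{|y|\le R\}$ from $Z_0$ to $Z_1$ with $d_W$-length at most $\sigma+\beta$. Keep the arc from its last point in $Z_0^\beta$ to the next point in $Z_1^\beta$, and parametrize it so that $|\gamma'|^2=2W(\gamma)$. On this arc $\int h\le\sigma+\beta$ and $h\ge2m_\beta$, so its duration is at most $C/m_\beta$. Join its ends to nearest points of $Z_0$ and $Z_1$ by segments run in unit time. This adds at most $C\beta$ to $\int h$. Centering the parametrization, extending by constants and mollifying slightly gives (b).

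For $W_0$, start from the segment $[0,1]$ and use an even mollifier.
\end{proof}

We call $(\eps,\beta)$ \emph{admissible} if $\beta$ is smaller than a suitable constant and $\eps T^2\le\beta^{17}$. For such a pair we set
\[
\delta=\eps T\beta^{-5},\qquad r=\beta\delta,\qquad\kappa=\beta^2/\delta,\qquad\ell=\delta\beta^{-3}.
\]
Then $\delta T\le\beta^{12}$ and $\eps\le\delta\le\beta^{13}$. Since $n\ge2$, we also have
\begin{equation}\label{scales}
\frac{\eps T}r=\beta^4,\qquad\frac{\eps T}{r^2\kappa}=\frac1{\ell\kappa}=\beta,\qquad
\frac{\ell^n}\eps=T\delta^{n-1}\beta^{-3n-5}\le\beta^{9n-17}\le\beta .
\end{equation}

\subsection{Photography map}

The following lemma replaces the choice of a good level set. Its proof combines the shifted grids of Kolmogorov and Ostrand \cite{Os} with the method of conditional expectations \cite{ES}. As in Guth's general position argument \cite{Gu}, the number of bad balls is controlled by the number of parameters. Put $I=[\beta,1-\beta]$.

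\begin{lemma}\label{average}
Let $K\subset\R^q$ be compact, $q\ge1$, let $0<\ell\le1$, and let $e\colon K\times M\times I\to[0,A]$ be continuous. There are functions $\theta_z\colon M\to I$, depending continuously on $z\in K$ in $H^1\cap C^0$, such that $|\nabla\theta_z|\le C/\ell$ and
\[
\int_Me(z,x,\theta_z(x))\,dv_g\le\int_M\frac1{|I|}\int_Ie(z,x,s)\,ds\,dv_g+CqA\ell^n .
\]
If $K=-K$, $0\notin K$ and $e(-z,x,1-s)=e(z,x,s)$, one can take $\theta_{-z}=1-\theta_z$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $g_1,\dots,g_J\colon K\times[-1,1]\to[0,A']$ be continuous. We claim that there are continuous functions $s_j\colon K\to[-1,1]$ with
\begin{equation}\label{select}
\sum_jg_j(z,s_j(z))\le\sum_j\min_sg_j(z,s)+(q+1)A' .
\end{equation}
Choose $\zeta>0$ so that $|g_j(z,s)-g_j(z',s)|\le A'/(2J)$ whenever $|z-z'|_\infty\le\zeta$. The open sets
\[
O_j=\Big\{t\in\R:\ \frac{2|t|}\zeta\in\Z+\Big(\frac j{J+1},\frac{j+1}{J+1}\Big)\Big\},\qquad1\le j\le J,
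\]
are pairwise disjoint. The set $K_j=K\cap(\R\setminus O_j)^q$ is a finite union of disjoint compact pieces, each contained in a box with sides at most $\zeta$.

In each piece choose a point $z_0$, and let $s_j$ be constant on the piece, equal to a minimizer of $g_j(z_0,\cdot)$. Extend $s_j$ to $K$ by Tietze's theorem. On $K_j$ we have $g_j(z,s_j(z))\le\min_sg_j(z,s)+A'/J$. Each coordinate of $z$ belongs to at most one $O_j$, so $z\notin K_j$ for at most $q$ indices. This proves \eqref{select}.

Suppose that $K=-K$, $0\notin K$ and $g_j(-z,-s)=g_j(z,s)$. For small $\zeta$ no piece meets its opposite. We then choose opposite constants on opposite pieces and take the odd part of the extension. This makes $s_j$ odd.

\emph{Step 2.} Let $(x_j)$ be a maximal $\ell$-separated subset of $M$, and put
\[
B_j=B(x_j,2\ell),\qquad\chi_j=\min\{1,(2-\dist(\cdot,x_j)/\ell)_+\}.
\]
The balls have volume at most $C\ell^n$. They can be split into at most $C$ classes, each consisting of disjoint balls. Let $\Lambda\colon\R\to I$ be the $2$-periodic function with $\Lambda(t)=\frac12+(1-2\beta)t$ for $|t|\le\frac12$ and $\Lambda(1-t)=\Lambda(t)$. For numbers $s_j\in[-1,1]$ consider
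\[
\theta=\Lambda\Big(\sum_js_j\chi_j\Big).
\]
This function satisfies $|\nabla\theta|\le C/\ell$ and depends continuously on $(s_j)$ in $H^1\cap C^0$.

Let the $s_j$ be independent and uniformly distributed. At each $x$ some $\chi_j$ equals $1$, so $\theta(x)$ is uniformly distributed in $I$. The expectation of $\int_Me(z,x,\theta(x))$ is therefore the double integral in the statement.

We now replace the random variables by continuous functions of $z$, one class at a time. Suppose that the earlier classes have been treated, and average over the variables of the later ones. For $j$ in the current class, the integral over $B_j$ is then a continuous function $g_j(z,s_j)\in[0,CA\ell^n]$. It involves no other variable of the class. The integral over the rest of $M$ involves no variable of the class at all. By Step 1 we can choose the $s_j(z)$ so that the expectation increases by at most $C(q+1)A\ell^n$. After at most $C$ such steps we obtain $\theta_z$.

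In the symmetric case $\Lambda(-t)=1-\Lambda(t)$ gives $g_j(-z,-s)=g_j(z,s)$ at each step. All the $s_j$ can thus be taken odd.
\end{proof}

We shall use the tangent to the concave function $\Pi$ at $a$, namely
\begin{equation}\label{Q}
Q(a,b)=\Pi(a)+(1-2a)(b-a)=\Pi(b)+(a-b)^2 .
\end{equation}

\begin{proposition}\label{photo}
Let $(\eps,\beta)$ be admissible, let $K\subset\R^q$ be compact, and let $f\colon K\to X$ be continuous. There is a continuous map $\CP\colon K\to H^1(M,\R^N)$ such that
\begin{equation}\label{photoest}
\frac1\sigma\CE_\eps(\CP(z))+\frac1\delta\int_MQ\big(S_rf(z),\phi(\CP(z))\big)\le(1+C\beta)F_\delta(f(z))+Cq\beta .
\end{equation}
If $W=W_0$, $K=-K$, $0\notin K$ and $f(-z)=1-f(z)$, one can take $\CP(-z)=1-\CP(z)$, with values in $[0,1]$.
\end{proposition}

\begin{proof}
Write $v=f(z)$ and $w=S_rv$. Since $\Pi$ is $1$-Lipschitz on $[0,1]$ and $r=\beta\delta$, Lemma~\ref{smooth} gives
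\begin{equation}\label{segment}
F_\delta((1-t)v+tw)\le(1+C\beta)F_\delta(v),\qquad0\le t\le1 .
\end{equation}
Put
\[
\mu=\sqrt{|\nabla w|^2+\kappa^2},\qquad\xi(x,s)=\frac{w(x)-s}{\eps\mu(x)} .
\]
We have $\kappa\le\mu\le C/r$ and $|\nabla\mu|\le C/r^2$. Consider the continuous function
\[
e(z,x,s)=\frac{h(\xi)}{\sigma\eps}+\frac1\delta Q\big(w,\phi(\gamma(\xi))\big),\qquad0\le e\le C/\eps .
\]
We estimate its mean over $s\in I$. Let $G=\{\beta/2\le w\le1-\beta/2\}$. By \eqref{scales} we have $\eps T\mu\le C\beta^4<\beta/2$, so $|\xi|>T$ outside $G$. On $G$ we have $\Pi(w)\ge\beta/4$, and hence
\begin{equation}\label{muG}
\mu\,\mathbf 1_G\le|\nabla w|+4\beta\,\Pi(w)/\delta .
\end{equation}
Changing variables from $s$ to $\xi$, we see that the mean of the first term of $e$ is at most $(1+C\beta)\mu\mathbf 1_G$.

For the second term, note that $\phi(\gamma(\xi))=\mathbf 1_{\{s<w\}}$ unless $|s-w|\le\eps T\mu$. The mean of $\phi(\gamma(\xi))$ therefore differs by at most $C\eps T\mu\mathbf 1_G$ from
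\[
b=\min\Big\{1,\frac{(w-\beta)_+}{1-2\beta}\Big\}.
\]
Since $(1-2w)(b-w)\le0$, we have $Q(w,b)\le\Pi(w)$. As $Q$ is affine in its second variable, the mean of the second term is at most $\Pi(w)/\delta+C\beta^5\mu\mathbf 1_G$. Together with \eqref{muG}, this bounds the mean of $e$ by $(1+C\beta)(|\nabla w|+\Pi(w)/\delta)$.

Let $\theta_z$ be given by Lemma~\ref{average}. By \eqref{scales} and \eqref{segment},
\begin{equation}\label{cost}
\int_Me(z,x,\theta_z(x))\le(1+C\beta)F_\delta(v)+Cq\beta .
\end{equation}
Define $\xi_z(x)=\xi(x,\theta_z(x))$ and
\[
\CP(z)=\gamma\circ\xi_z .
\]
This is continuous in $H^1$, because $w$ depends continuously on $z$ in $C^2$ and $\theta_z$ does so in $H^1\cap C^0$. Where $|\xi_z|>T$, the energy density of $\CP(z)$ vanishes. Elsewhere \eqref{scales} gives
\[
\eps|\nabla\xi_z|\le\frac{|\nabla w|+|\nabla\theta_z|+\eps T|\nabla\mu|}\mu\le1+C\beta .
\]
The energy density is thus at most $(1+C\beta)h(\xi_z)/\eps$, and \eqref{photoest} follows from \eqref{cost}.

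In the symmetric case, $(z,s)\mapsto(-z,1-s)$ changes $(w,\mu,\xi)$ into $(1-w,\mu,-\xi)$ and preserves $e$. The last part of Lemma~\ref{average} then applies.
\end{proof}

\subsection{Barycenter map}

The role of the barycenter is played by the continuous map
\[
\CB\colon H^1(M,\R^N)\to X,\qquad\CB(u)=\phi\circ u .
\]
It records the region occupied by the phases in $Z_1$.

\begin{lemma}\label{bary}
Let $(\eps,\beta)$ be admissible. Then
\begin{equation}\label{baryest}
F_\delta(\CB(u))\le F_{\delta/2}(\CB(u))\le(1+C\beta)\CE_\eps(u)/\sigma .
\end{equation}
If $f$ and $\CP$ are as in Proposition~\ref{photo}, there is a homotopy $f_t$ from $f$ to $\CB\circ\CP$ with
\begin{equation}\label{homotopy}
F_\delta(f_t(z))\le(1+C\beta)F_\delta(f(z))+Cq\beta .
\end{equation}
Moreover,
\begin{equation}\label{close}
\|\CB(\CP(z))-f(z)\|_{L^2}^2\le C\delta\big(F_\delta(f(z))+q\big).
\end{equation}
\end{lemma}

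\begin{proof}
Lemma~\ref{profile}(a) and the inequality $\sqrt{2W(u)}|\nabla u|\le\frac\eps2|\nabla u|^2+W(u)/\eps$ give
\[
\|D\CB(u)\|\le(1+C\beta)\CE_\eps(u)/\sigma,\qquad\frac2\delta\int_M\Pi(\CB(u))\le2\beta^5\CE_\eps(u).
\]
This proves \eqref{baryest}.

Put $v=f(z)$, $w=S_rv$ and $\tilde v=\CB(\CP(z))$. The homotopy follows the segment from $v$ to $w$, where \eqref{segment} applies, and then the segment from $w$ to $\tilde v$. Total variation is convex and $\Pi$ lies below its tangents, so
\[
F_\delta((1-t)w+t\tilde v)\le(1-t)F_\delta(w)+t\Big(\|D\tilde v\|+\frac1\delta\int_MQ(w,\tilde v)\Big).
\]
Now \eqref{homotopy} follows from \eqref{photoest}, \eqref{segment} and \eqref{baryest}.

Finally, $\|\tilde v-w\|_{L^2}^2\le\int Q(w,\tilde v)$ by \eqref{Q}, and $\|w-v\|_{L^2}^2\le Cr\|Dv\|$. This gives \eqref{close}.
\end{proof}

Iterating $\CB\circ\CP$ for the quartic potential compares $F_\delta$ with the perimeter.

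\begin{lemma}\label{compare}
For small $\delta$ and all $p\ge1$ we have $\omega_p-Cp\,\delta^{1/13}\le c_p(F_\delta)\le\omega_p$.
\end{lemma}

\begin{proof}
The upper bound holds because $\CC\subset X$. Let $t_0>c_p(F_\delta)$. Take a $p$-essential complex $K$ as in \eqref{embed} and an equivariant map $f^0\colon K\to X$ with $F_\delta\circ f^0\le t_0$.

For $W_0$ we have $T(\beta)\le C_1/\beta$. Put
\[
\delta_j=2^{-j}\delta,\qquad\beta_j=(C_1\delta_j)^{1/13},\qquad\eps_j=\beta_j^5\delta_j/T(\beta_j).
\]
The pair $(\eps_j,\beta_j)$ is admissible for $W_0$, and its associated scale is $\delta_j$. Given $f^j$, let $f^{j+1}$ be the corresponding equivariant map $\CB\circ\CP$, and put $t_{j+1}=\sup F_{\delta_{j+1}}\circ f^{j+1}$. By \eqref{photoest} and \eqref{baryest},
\[
t_{j+1}+p\le(1+C\delta_j^{1/13})(t_j+p).
\]
Hence $t_j+p\le(1+C\delta^{1/13})(t_0+p)$ for all $j$.

By \eqref{close}, the maps $f^j$ converge in $L^2$, uniformly on $K$, to a continuous equivariant map $f^\infty$. Since $\int\Pi(f^j(z))\le\delta_jt_j\to0$, each $f^\infty(z)$ is a characteristic function. Lower semicontinuity of the total variation gives
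\[
\omega_p\le t_0+C\delta^{1/13}(t_0+p).
\]
Let $t_0\downarrow c_p(F_\delta)$ and use $c_p(F_\delta)\le\omega_p\le Cp$.
\end{proof}

\begin{remark}\label{dey}
For $W_0$ both maps are equivariant, provided that $u$ is truncated to $[0,1]$ before applying $\CB$. Therefore $|c_p(\CE_\eps)-\sigma\omega_p|\le Cp\,\eps^{1/19}$ for fixed $p$ and small $\eps$. This is a quantitative form of Dey's theorem \cite{De}. Comparing the two statements also shows that, in his setting, the no concentration of mass condition does not change $\omega_p$.
\end{remark}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $(\eps,\beta)$ be admissible. We apply Theorem~\ref{D} with $E=\CE_\eps/\sigma$ and $F=F_\delta$. Condition (E1) is Lemma~\ref{PS}.

Fix $C_2$ with $\omega_p\le C_2p$. A compact polyhedron of dimension at most $p$ embeds in $\R^{2p+2}$. By \eqref{photoest}, \eqref{baryest} and \eqref{homotopy}, conditions (E2) and (E3) hold up to the level $(C_2+1)p$ with $\eta=C_3p\beta$. Suppose that $9C_3p\beta\le1$. Then
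\[
L=c_p(F_\delta)+3(p+2)\eta\le(C_2+1)p\le C/\beta<\vol(M)/(4\delta),
\]
so $X^L$ has no fixed point. Theorem~\ref{D}, Lemma~\ref{compare} and $\delta\le\beta^{13}$ now give a solution $u$ of index at most $p$ with
\begin{equation}\label{final}
|\CE_\eps(u)-\sigma\omega_p|\le Cp^2\beta .
\end{equation}
If $p^2\beta$ is smaller than a suitable constant, the energy of $u$ lies in $[\sigma\omega_1/2,\,C/\beta]$. By (A2), a constant solution has energy $0$ or at least $c/\eps\ge c\beta^{-13}$. So $u$ is nonconstant.

For fixed $p$, choose $\beta=\beta(\eps)\to0$ so slowly that the pair remains admissible. This proves the first assertion. Under (A3) we may take $\beta=C\eps^\alpha$, and \eqref{final} becomes \eqref{rate}.

In the range of \eqref{rate} the error is bounded. By Lemma~\ref{growth}, the numbers $\omega_p$ have bounded gaps and reach $c\eps^{-\alpha/(2n)}$ in that range. Hence every subinterval of $[0,c\eps^{-\alpha/(2n)}]$ of a sufficiently large fixed length contains the energy of a nonconstant solution. The count follows.
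\end{proof}

\section{Proof of Theorem~\ref{C}}

Translate the target so that $y_0=0$, and put $V=W-W(0)$. Then $\inf V<0$, $D^2V$ is bounded, and $|V(y)|\le C|y|^2$. For some $\rho>0$,
\begin{equation}\label{V}
V(y)\ge c|y|^2\quad\text{and}\quad|\nabla V(y)|\ge c|y|\qquad\text{if }|y|\le\rho\text{ or if }|y|\text{ is large}.
\end{equation}
We work on $M_\eps=(M,\eps^{-2}g)$. Unless stated otherwise, distances, gradients and integrals refer to this metric. Put
\[
J_\eps(u)=\int_{M_\eps}\Big(\frac12|\nabla u|^2+V(u)\Big)=\eps^{1-n}\big(\CE_\eps(u)-\CE_\eps(0)\big),
\]
and let $J$ be the same integral over $\R^n$. The integer $k$ is fixed, and constants may depend on it.

\subsection{The limit problem}

We use the existence theorem of Brezis and Lieb \cite{BL} and the symmetry theorem of Byeon, Jeanjean and Mari\c s \cite{BJM}. For our potential, and for every $n\ge2$, they give the following.

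\begin{theorem}
There is a nonzero radial solution $U\in H^1(\R^n,\R^N)$ of $\Delta U=\nabla V(U)$ that minimizes $\int|\nabla u|^2$ among all nonzero $u\in H^1(\R^n,\R^N)$ with $\int V(u)\le\int V(U)$.
\end{theorem}

Since $D^2V(0)>0$, both $U$ and $\nabla U$ decay exponentially. Using Pohozaev's identity, we set
\[
D=\frac12\int|\nabla U|^2,\qquad v_*=-\int V(U)=\frac{n-2}nD,\qquad c_*=J(U)=D-v_*>0 .
\]
For $u\in H^1(\R^n,\R^N)$, minimality implies
\begin{equation}\label{sharp}
A:=\frac12\int|\nabla u|^2<D\quad\Longrightarrow\quad-\int V(u)\le\frac{n-2}nA .
\end{equation}
This is immediate for $n=2$. For $n\ge3$, a dilation of $u$ gives $-\int V(u)\le v_*(A/D)^{n/(n-2)}$, and \eqref{sharp} follows.

The function $Y=x\cdot\nabla U$ solves $-\Delta Y+D^2V(U)Y=-2\Delta U$. Hence
\[
J''(U)[Y,Y]=2(2-n)D\le0,\qquad J''(U)[Y,U]=4D .
\]
Thus $J''(U)$ is negative on $Y-tU$ for small $t>0$. By density, it is negative on some radial $\varphi\in C_c^\infty$. After a small perturbation, and a change of sign if needed, we also have $\int\nabla V(U)\cdot\varphi<0$. Put $U_t=U+t\varphi$ and fix a small $t_0>0$. Then $U_t\ne0$ for $|t|\le t_0$, and
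\begin{equation}\label{path}
J(U_t)\le c_*-ct^2\quad(|t|\le t_0),\qquad-\int V(U_{-t_0})<v_*<-\int V(U_{t_0}).
\end{equation}

We regard radial maps as functions of the radius. Fix $R_0$ such that $\varphi=0$ and $|U|\le\rho$ on $[R_0,\infty)$. On that interval the density $\mathcal L_t=\frac12|U_t'|^2+V(U_t)$ equals $\mathcal L_0$. It is positive there, by \eqref{V} and uniqueness for the radial ordinary differential equation.

\subsection{Photography map}

Let $K_\eps$ be the compact set of unordered $k$-tuples $z=\{(x_i,t_i)\}$ in $M_\eps\times\R$ such that
\[
\dist(x_i,x_j)\ge2R_0\quad(i\ne j),\qquad\dist(x_i,\partial M)\ge R_0,\qquad|t_i|\le t_0 .
\]
Let $K_\eps'$ be the subset where at least one of these inequalities is an equality. Then $K_\eps\setminus K_\eps'$ is a manifold without boundary, of dimension $k(n+1)$. Define
\[
\CP(z)=U\big(\min_i\dist(\cdot,x_i)\big)+\sum_it_i\,\varphi\big(\dist(\cdot,x_i)\big).
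\]
The distance functions vary continuously in $C^0$, and their gradients have norm one almost everywhere. They therefore vary continuously in $H^1$, and so does $\CP(z)$.

\begin{proposition}\label{photo2}
There is $\kappa_0>0$ such that
\[
\limsup_{\eps\to0}\max_{K_\eps}J_\eps\circ\CP\le kc_*,\qquad\limsup_{\eps\to0}\max_{K'_\eps}J_\eps\circ\CP\le kc_*-\kappa_0 .
\]
\end{proposition}

\begin{proof}
Partition $M_\eps$ into the Voronoi cells $C_i$ of the points $x_i$. Since $C_i\supset B(x_i,R_0)$,
\[
J_\eps(\CP(z))=\sum_i\int_{C_i}\mathcal L_{t_i}(\dist(\cdot,x_i)).
\]
Consider any sequence $\eps\to0$ and any $z_\eps\in K_\eps$. Along a subsequence, each $t_i$ converges, and $(M_\eps,x_i)$ converges to $\R^n$ or to a half-space. The cell $C_i$ converges to an intersection $C_i^\infty$ of half-spaces containing $B(0,R_0)$, possibly to all of $\R^n$.

Balls of radius $s$ have volume at most $Cs^n$, and $\mathcal L_t$ decays exponentially. The $i$-th term therefore converges to
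\[
J(U_{t_i})-\int_{\R^n\setminus C_i^\infty}\mathcal L_0(|x|)\,dx\le c_*-ct_i^2 .
\]
This proves the first bound. If $z_\eps\in K_\eps'$, then for some $i$ either $|t_i|=t_0$, or $C_i^\infty$ misses a half-space at distance $R_0$ from the origin. In both cases a fixed positive amount is lost.
\end{proof}

\subsection{Barycenter map}

Fix disjoint closed geodesic balls $B_1,\dots,B_k$ in the interior of $(M,g)$, of total volume at most $\vol(M)/4$. We take them small enough to carry normal coordinates $\zeta_i\colon B_i\to\R^n$. The balls and the coordinates do not depend on $\eps$. Put
\[
\Omega=M\setminus\bigcup_iB_i,\qquad O(u)=\int_\Omega\big(|\nabla u|^2+|u|^2\big).
\]
For a fixed subcritical exponent $s>2$ we have $V(y)\ge c|y|^2-C|y|^s$. The rescaled domains $\Omega$ satisfy a uniform cone condition, so the constant of the embedding $H^1\subset L^s$ is uniform for $\eps\le1$. Hence there are $a,b>0$, independent of $\eps$, such that
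\begin{equation}\label{outer}
O(u)\le b\quad\Longrightarrow\quad\int_\Omega\Big(\frac12|\nabla u|^2+V(u)\Big)\ge a\,O(u).
\end{equation}

For small $\tau>0$ let $\Phi(y)=y-\tau\nabla V(y)$. This map is $(1+C\tau)$-Lipschitz, fixes $0$, and satisfies
\begin{equation}\label{step}
V(\Phi(y))\le V(y)-\frac\tau2|\nabla V(y)|^2 .
\end{equation}
We define the continuous map $\CB\colon H^1(M,\R^N)\to(\R^n\times\R)^k$ by
\[
\CB(u)=\Big(\int_{B_i}\zeta_i|\nabla u|^2,\ -\int_{B_i}V(\Phi(u))-v_*-\tau\Big)_{i=1}^k .
\]
The next proof uses concentration-compactness \cite{Li}, together with Aubin's observation that vanishing moments improve Sobolev constants \cite{Au}.

\begin{proposition}\label{bary2}
Let $\eta\in(0,D)$, and let $\tau\in(0,\eta)$ be small in terms of $\eta$. The following holds for all small $\eps$. If $\CB(u)=0$, $O(u)\le b$ and $J_\eps(u)\le kc_*+1$, then
\begin{equation}\label{lower}
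\frac12\int_{B_i}|\nabla u|^2\ge D-\eta\quad\text{for all }i,\qquad J_\eps(u)\ge kc_*-2k\eta+a\,O(u).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{outer}, \eqref{step} and $\CB(u)=0$,
\begin{equation}\label{split}
J_\eps(u)\ge a\,O(u)+\sum_i\Big(\frac12\int_{B_i}|\nabla u|^2-v_*-\tau+\frac\tau2\int_{B_i}|\nabla V(u)|^2\Big).
\end{equation}
So the first inequality in \eqref{lower} implies the second.

\emph{Step 1: a bound in $H^1(M_\eps)$.} From \eqref{split} and $O(u)\le b$ we get
\[
\int_{M_\eps}\big(|\nabla u|^2+|\nabla V(u)|^2\big)\le C_\tau .
\]
By \eqref{V}, the function $\chi=\min\{|u|^2,\rho^2\}$ satisfies $|\nabla\chi|\le C|\nabla V(u)||\nabla u|$. Thus $\int|\nabla\chi|\le C_\tau$.

The set $\{\chi>\rho^2/4\}$ has volume at most $\frac14\vol(M_\eps)+4b/\rho^2$, which is less than $\frac12\vol(M_\eps)$ for small $\eps$. The coarea formula and the scale invariant relative isoperimetric inequality give $\vol\{|u|\ge\rho\}\le C_\tau$. By \eqref{V} again, $\int|u|^2\le C_\tau$.

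\emph{Step 2: localization.} Suppose that the first inequality in \eqref{lower} fails on $B=B_i$ for a sequence $u_\eps$ with $\eps\to0$. Along a subsequence, the measures
\[
\tfrac12|\nabla u_\eps|^2\,dv_{\eps^{-2}g}\qquad\text{and}\qquad(|\nabla u_\eps|^2+|u_\eps|^2)\,dv_{\eps^{-2}g},
\]
restricted to $B$, converge weakly to finite measures $\mu$ and $m$. We have $A=\mu(B)\le D-\eta$ and $\int\zeta_i\,d\mu=0$. For $x\in\partial B$, the scalar product of the last identity with $\zeta_i(x)$ gives $\mu(\{x\})\le A/2$.

Fix a small $s>0$. We can partition $B$ into finitely many Borel sets $Q$, whose boundaries relative to $B$ are $m$-null, of the following two kinds:
\begin{itemize}
\item $Q$ lies in an interior chart of $B$, and $\mu(Q)\le A$;
\item $Q$ lies in a chart that flattens $\partial B$, and $\mu(Q)\le A/2+s$.
\end{itemize}
All the charts are chosen $(1+s)$-bi-Lipschitz.

Multiply $\Phi(u_\eps)$ by $\min\{1,\dist(\cdot,B\setminus Q)\}$, where the distance is that of $M_\eps$. Since $|V(y)|\le C|y|^2$ and the relative boundary of $Q$ is $m$-null, this changes the Dirichlet and potential integrals over $Q$ by $o(1)$. Transplant the result to $\R^n$ by the rescaled chart, and reflect it evenly if $Q$ is of the second kind. Half of its Dirichlet integral is at most
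\[
(1+C\tau)(1+Cs)(A+2s)+o(1).
\]
We choose $\tau$ so that $(1+C\tau)(D-\eta)<D$. Then \eqref{sharp} applies for small $s$. Reflection doubles both of its sides, so in both cases
\[
-\int_QV(\Phi(u_\eps))\le\frac{n-2}n(1+C\tau)\mu(Q)+Cs\,m(Q)+o(1).
\]
Sum over $Q$, let $\eps\to0$, and then let $s\to0$. Since $\CB(u_\eps)=0$, we obtain
\[
v_*+\tau\le\frac{n-2}n(1+C\tau)A\le v_*,
\]
which is a contradiction.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Fix $\eta>0$ with $3k\eta<\min\{\kappa_0,ab/2,D,1\}$, and then fix a small $\tau$. We show that for all small $\eps$ the functional $J_\eps$ has a critical value in $[kc_*-3k\eta,kc_*+3k\eta]$.

We first compute the degree modulo $2$ of $\CB\circ\CP$ at $0$ on the open set
\[
\{z\in K_\eps\setminus K_\eps':O(\CP(z))<b\}.
\]
Consider zeros $z_\eps$ with $O(\CP(z_\eps))\le b$ and $\eps\to0$. The Dirichlet energy of $\CP(z_\eps)$ concentrates at the limits in $M$ of the $k$ points $x_j$. By \eqref{lower}, each $B_i$ contains the limit of one of these points, and therefore of exactly one. The condition $\int_{B_i}\zeta_i|\nabla u|^2=0$ forces this limit to be the center. Thus, for small $\eps$, all such zeros lie in the box
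\[
\prod_i\big(\tfrac12B_i\times[-t_0,t_0]\big)\subset K_\eps .
\]
On this box $O\circ\CP\to0$, and $\CB\circ\CP$ converges uniformly to the map with components
\[
(x_i,t_i)\longmapsto\Big(\zeta_i(x_i)\int_{\R^n}|\nabla U_{t_i}|^2,\ -\int_{\R^n}V(\Phi(U_{t_i}))-v_*-\tau\Big).
\]
By \eqref{path}, for small $\tau$ the last entry has opposite signs at $t_i=\pm t_0$. The degree is therefore $1$.

Suppose now that there is no critical value in the interval. By the deformation lemma and Proposition~\ref{photo2}, there is a homotopy $\CP_t$, starting at $\CP$, along which $J_\eps$ does not increase and such that $J_\eps\circ\CP_1\le kc_*-3k\eta$. Consider the compact set
\[
S=\{(t,z)\in[0,1]\times K_\eps:\ O(\CP_t(z))\le b,\ \CB(\CP_t(z))=0\}.
\]
On $S$, Proposition~\ref{bary2} gives
\[
kc_*-2k\eta+a\,O(\CP_t(z))\le J_\eps(\CP_t(z))\le kc_*+3k\eta .
\]
Hence $S$ contains no point with $O(\CP_t(z))=b$ and no point with $t=1$. By Proposition~\ref{photo2}, it contains no point with $z\in K_\eps'$. Homotopy invariance then shows that the degree computed above is $0$, a contradiction.

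Since $\eta$ is arbitrary, we obtain critical points with $J_\eps(u_{\eps,k})\to kc_*$. By (A2), a constant solution has $J_\eps=0$ or $|J_\eps|\ge c\eps^{-n}$. So these critical points are nonconstant for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If one of the two minimizers is not global, we apply Theorem~\ref{C} with $k=1,\dots,j$. Otherwise both are isolated points of $Z$. We then apply Theorem~\ref{B} with $Z_0$ equal to one of them. By Lemma~\ref{growth}, the sequence $\omega_p$ takes infinitely many values, and this gives $j$ distinct energies for small $\eps$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACNPP} J. H. Andrade, D. Corona, S. Nardulli, P. Piccione, R. Ponciano, \emph{From bubbles to clusters: multiple solutions to the Allen--Cahn system}, arXiv:2410.17026.
\bibitem{ANP} J. H. Andrade, S. Nardulli, R. Ponciano, \emph{Survey on topological methods for Allen--Cahn equations and systems}, arXiv:2604.23920.
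\bibitem{Au} T. Aubin, \emph{Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la transformation conforme de la courbure scalaire}, J. Funct. Anal. 32 (1979).
\bibitem{BB} A. Bahri, H. Berestycki, \emph{A perturbation method in critical point theory and applications}, Trans. Amer. Math. Soc. 267 (1981).
\bibitem{BCo} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{Ba} S. Baldo, \emph{Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).
\bibitem{BC} V. Benci, G. Cerami, \emph{Multiple positive solutions of some elliptic problems via the Morse theory and the domain topology}, Calc. Var. 2 (1994).
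\bibitem{BNOP} V. Benci, S. Nardulli, L. E. Osorio Acevedo, P. Piccione, \emph{Lusternik--Schnirelman and Morse theory for the Van der Waals--Cahn--Hilliard equation with volume constraint}, Nonlinear Anal. 220 (2022).
\bibitem{BL} H. Brezis, E. H. Lieb, \emph{Minimum action solutions of some vector field equations}, Comm. Math. Phys. 96 (1984).
\bibitem{BJM} J. Byeon, L. Jeanjean, M. Mari\c s, \emph{Symmetry and monotonicity of least energy solutions}, Calc. Var. 36 (2009).
\bibitem{BT} J. Byeon, K. Tanaka, \emph{Semiclassical standing waves with clustering peaks for nonlinear Schr\"odinger equations}, Mem. Amer. Math. Soc. 229 (2014).
\bibitem{CI} N. Chafee, E. F. Infante, \emph{A bifurcation problem for a nonlinear partial differential equation of parabolic type}, Applicable Anal. 4 (1974).
\bibitem{CNOOP} D. Corona, S. Nardulli, R. Oliver-Bonafoux, G. Orlandi, P. Piccione, \emph{Multiplicity results for mass constrained Allen--Cahn equations on Riemannian manifolds with boundary}, arXiv:2401.17847.
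\bibitem{DMP} E. N. Dancer, A. M. Micheletti, A. Pistoia, \emph{Multipeak solutions for some singularly perturbed nonlinear elliptic problems on Riemannian manifolds}, Manuscripta Math. 128 (2009).
\bibitem{DL} M. Degiovanni, S. Lancelotti, \emph{Perturbations of even nonsmooth functionals}, Differential Integral Equations 8 (1995).
\bibitem{De} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. 32 (2022).
\bibitem{ES} P. Erd\H os, J. L. Selfridge, \emph{On a combinatorial game}, J. Combin. Theory Ser. A 14 (1973).
\bibitem{GG} P. Gaspar, M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. 57 (2018).
\bibitem{Gr} M. Gromov, \emph{Dimension, non-linear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988.
\bibitem{GW} C. Gui, J. Wei, \emph{Multiple interior peak solutions for some singularly perturbed Neumann problems}, J. Differential Equations 158 (1999).
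\bibitem{Gu} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).
\bibitem{JS} R. L. Jerrard, P. Sternberg, \emph{Critical points via $\Gamma$-convergence: general theory and applications}, J. Eur. Math. Soc. 11 (2009).
\bibitem{LNW} F.-H. Lin, W.-M. Ni, J. Wei, \emph{On the number of interior peak solutions for a singularly perturbed Neumann problem}, Comm. Pure Appl. Math. 60 (2007).
\bibitem{LMN} Y. Liokumovich, F. C. Marques, A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).
\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoamericana 1 (1985).
\bibitem{MP} A. Marino, G. Prodi, \emph{Metodi perturbativi nella teoria di Morse}, Boll. Un. Mat. Ital. 11 (1975).
\bibitem{Mo} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987).
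\bibitem{Os} P. A. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. 71 (1965).
\bibitem{PR} F. Pacard, M. Ritor\'e, \emph{From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. 64 (2003).
\bibitem{Pa} D. Passaseo, \emph{Multiplicity of critical points for some functionals related to the minimal surfaces problem}, Calc. Var. 6 (1998).
\bibitem{Zh} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020).
\end{thebibliography}

\end{document}
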